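\documentclass[12pt]{amsart}
\usepackage[parfill]{parskip}
\usepackage{amsmath,amssymb,hyperref,times}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{problem}{Problem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks[3]
\newcommand{\dd}{\mathop{}\!\mathrm{d}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Sp}{\mathbb{S}}

\begin{document}

\title[Yamabe minimizers on products of spheres]{Uniqueness results for Yamabe minimizers on products of spheres and on manifolds with parallel Ricci tensor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which products of two round spheres are Yamabe metrics. For all $m,n\geq2$, the product metric on $\Sp^m(r_1)\times\Sp^n(r_2)$ minimizes the Yamabe functional if and only if $\frac{m-1}{n}\leq r_1^2/r_2^2\leq\frac{m}{n-1}$, and it is then the only minimizer up to scaling. More generally, every closed $N$-manifold with parallel Ricci tensor and $0<\Ric\leq\frac{R}{N-1}g$ is a Yamabe minimizer.

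The proof splits the critical Sobolev inequality on a product into two variational problems, one on each factor. Both are solved by combining a P-function with the Pohozaev identities of a closed conformal vector field.
\end{abstract}
\maketitle

\section{Introduction}

Let $(M^N,g)$, $N\geq3$, be a closed connected Riemannian manifold with constant scalar curvature $R>0$, and let $p=\frac{2N}{N-2}$. Throughout the paper, volume measures are normalized to have total mass one. The metric $g$ is called a \emph{Yamabe metric} if it minimizes the normalized total scalar curvature in its conformal class, that is, if
\begin{align}\label{eq.Yamabe}
 \|u\|_p^2\leq\int_M u^2+\frac{4(N-1)}{(N-2)R}\int_M|\nabla u|^2,\qquad\forall u\in H^1(M).
\end{align}
By a theorem of Obata \cite{Oba71} and the solution of the Yamabe problem \cite{LP87}, Einstein metrics have this property. For other metrics it is hard to decide. The second variation of \eqref{eq.Yamabe} at $u=1$ gives the necessary condition
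\begin{align}\label{eq.stable}
 \lambda_1(g)\geq\frac{R}{N-1},
\end{align}
where $\lambda_1$ is the first positive eigenvalue of $-\Delta$. Kobayashi \cite{Kob85} and Schoen \cite{Sch89} showed that \eqref{eq.stable} is also sufficient on $\Sp^1(r_1)\times\Sp^n(r_2)$. Their analysis depends on local conformal flatness, which is lost when both spheres have dimension at least two. This leaves the following question.

\begin{problem}\label{prob}
Let $m,n\geq2$. For which radii is the product metric on $\Sp^m(r_1)\times\Sp^n(r_2)$ a Yamabe metric? Is \eqref{eq.stable} sufficient?
\end{problem}

We refer to LeBrun \cite{LeB23} for the four-dimensional background and its ties to static potentials and the Yamabe invariant. To our knowledge, the best positive result on Problem \ref{prob} is perturbative.

\begin{theorem}[B\"ohm-Wang-Ziller, \cite{BWZ04}]\label{thm.BWZ}
Let $g_0$ be an Einstein metric on a closed manifold, other than a round sphere. Then every metric of constant scalar curvature sufficiently close to $g_0$ is a Yamabe metric.
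\end{theorem}

This covers an unspecified neighborhood of the Einstein ratio $r_1^2/r_2^2=\frac{m-1}{n-1}$. Local rigidity and bifurcation along families of product metrics were studied by de Lima-Piccione-Zedda \cite{dLPZ12}. Limits of, and lower bounds for, Yamabe constants of products can be found in \cite{AFP07,PR11,ADH13,Sun25}.

Our first result answers Problem \ref{prob} in all dimensions.

\begin{theorem}\label{thm.spheres}
Let $m,n\geq2$. The product metric on $\Sp^m(r_1)\times\Sp^n(r_2)$ is a Yamabe metric if and only if
\begin{align}\label{eq.range}
 \frac{m-1}{n}\leq\frac{r_1^2}{r_2^2}\leq\frac{m}{n-1},
\end{align}
which is equivalent to \eqref{eq.stable}. In this range, endpoints included, it is the only Yamabe metric in its conformal class up to scaling.
\end{theorem}

\begin{remark}
On $\Sp^2\times\Sp^2$ the range is $\frac12\leq r_1^2/r_2^2\leq2$, and there the Yamabe constant equals $8\pi(\frac{r_1}{r_2}+\frac{r_2}{r_1})$. It increases from $16\pi$ at the Einstein metric to $12\sqrt2\,\pi$ at the endpoints.
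\end{remark}

The sufficiency of \eqref{eq.range} is a special case of an extension of the minimizing property of Einstein metrics.

\begin{theorem}\label{thm.parallel}
Let $(M^N,g)$ be a closed connected Riemannian manifold which is not Einstein and satisfies
\begin{align*}
 \nabla\Ric=0,\qquad 0<\Ric\leq\frac{R}{N-1}\,g.
\end{align*}
Then \eqref{eq.Yamabe} holds, with equality only for constant functions.
\end{theorem}

\begin{remark}
By Theorem \ref{thm.spheres}, the constant $\frac1{N-1}$ cannot be increased in any dimension $N\geq4$. Both theorems concern minimizers. We make no claim about conformal metrics of constant scalar curvature with higher energy.
\end{remark}

These results follow from a Sobolev inequality that requires only lower Ricci bounds.

\begin{theorem}\label{thm.Sobolev}
Let $M_1^m$ and $M_2^n$ $(m,n\geq2)$ be closed connected Riemannian manifolds with $\Ric_{M_1}\geq m-1$ and $\Ric_{M_2}\geq n-1$. Let $N=m+n$ and $p=\frac{2N}{N-2}$. Then for every $u\in H^1(M_1\times M_2)$,
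\begin{align}\label{eq.Sobolev}
 \frac{\|u\|_p^2-\|u\|_2^2}{p-2}\leq\frac1m\int|\nabla_1u|^2+\frac1{n-1}\int|\nabla_2u|^2,
\end{align}
where $\nabla_i$ is the gradient along $M_i$. Equality holds only for constant functions.
\end{theorem}

\begin{remark}
The coefficient $\frac1m$ is optimal when $M_1=\Sp^m$, because $\lambda_1(\Sp^m)=m$. The inequality of Ilias \cite{Ili83} and Bidaut-V\'eron-V\'eron \cite{BVV91}, applied after scaling the factors to a common Ricci bound, has the coefficients $\frac{N-1}{N(m-1)}$ and $\frac{N-1}{N(n-1)}$. It is the average, with weights $\frac mN$ and $\frac nN$, of \eqref{eq.Sobolev} and its version with the factors exchanged.
\end{remark}

The method is adapted from Cai's work \cite{Cai25} on harmonic functions with a nonlinear boundary condition, which in turn develops an idea of Wang \cite{Wan22}. There, a subcritical equation is read as a critical one in a larger dimension. That dimension dictates the P-function, and a closed conformal vector field supplies Pohozaev identities for the terms that have no sign. In our setting the larger dimension is $N$, and the exponent $p$ is subcritical on each factor. The product carries no nontrivial closed conformal vector field, but each sphere does, namely $\sin\theta\,\partial_\theta=-\nabla\cos\theta$. So the main task is to separate the factors without losing too much.

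To do this we record two quantities on each fiber $\{y\}\times M_2$:
\begin{align}\label{eq.Uj}
 U:=\|u\|_{L^q(M_2)},\qquad j:=U^{-p}\int_{M_2}u^p\geq1,\qquad\text{where } q:=1+\frac p2=\frac{2(N-1)}{N-2}.
\end{align}
Here $j$ measures concentration along the fiber, and $j=1$ exactly when $u$ is constant on it. Fiberwise norms were used for Yamabe constants of products by Ammann-Dahl-Humbert \cite{ADH13}. The pair of exponents $(q,p)$ is that of Del Pino-Dolbeault \cite{DD02} and of the transport proof of the Sobolev inequality \cite{CNV04}. With this choice, the Cauchy-Schwarz inequality used in the reduction is an equality on Euclidean bubbles.

In Section \ref{sec2} we bound the energy of a fiber from below in terms of $U$ and $j$. Section \ref{sec3} treats the resulting problem for the pair $(U,j)$ on the first factor. Theorems \ref{thm.spheres}, \ref{thm.parallel} and \ref{thm.Sobolev} are deduced in Section \ref{sec4}.

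\section{An inequality on the second factor}\label{sec2}

In Sections \ref{sec2} and \ref{sec3} we fix $m,n\geq2$, keep the notation $N,p,q$, and set
\begin{align}\label{eq.k}
 \lambda:=\frac{m}{p-2}=\frac{m(N-2)}4,\qquad \beta:=1+\frac{2(m-1)}n,\qquad
 k(j):=\frac{(m-1)j^{-1}+nj^{\beta}}{N-1}.
\end{align}
The function $k$ is strictly convex, $k(1)=k'(1)=1$, and $k'(j)\to\infty$ as $j\to\infty$.

We recall the standard properties of spherical rearrangement. The gradient estimate is a consequence of the L\'evy-Gromov isoperimetric inequality \cite{BM82,Ili83}. For the contraction property see \cite{Bae19}.

\begin{lemma}\label{lem.rearr}
Let $M^d$ $(d\geq2)$ be closed and connected with $\Ric\geq d-1$. For $f\geq0$ on $M$, let $f^*$ be the nonincreasing function of the polar angle $\theta\in[0,\pi]$ on $\Sp^d$ that has the same distribution as $f$. Then for $s\in\{2,\infty\}$ and nonnegative $f,h\in W^{1,s}(M)$,
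\begin{align*}
 \|\nabla f^*\|_s\leq\|\nabla f\|_s,\qquad\|f^*-h^*\|_s\leq\|f-h\|_s.
\end{align*}
\end{lemma}

Our first P-function appears in the following classification.

\begin{lemma}\label{lem.P}
Let $c,\mu\in\mathbb R$, and let $v=v(\theta)$ be a smooth, positive, nonconstant and nondecreasing solution on $\Sp^n$ of
\begin{align}\label{eq.v}
 2v\Delta v=N|\nabla v|^2+(m-n)v^2-2mcv+\mu.
\end{align}
Then $\Delta v=n(c-v)$.
\end{lemma}

\begin{proof}
Define
\begin{align*}
 P:=\Delta v+n(v-c)=\frac{N(|\nabla v|^2+v^2)+\mu}{2v}-Nc,\qquad w:=v''-\cot\theta\,v'.
\end{align*}
Since $\Delta v=nv''-(n-1)w$, we have $n(v''+v-c)=P+(n-1)w$. The second expression for $P$ gives $(vP)'=Nv'(v''+v-c)$. Hence
\begin{align}\label{eq.P'}
 P'=\frac{v'}{nv}\big(mP+N(n-1)w\big).
\end{align}
Differentiating $P=w+n\cot\theta\,v'+n(v-c)$ gives $P'=w'+n\cot\theta\,w$, that is,
\begin{align}\label{eq.Poho1}
 (\sin^n\theta\,w)'=\sin^n\theta\,P'.
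\end{align}
This is the Pohozaev identity of the field $\sin\theta\,\partial_\theta$. By \eqref{eq.P'} and \eqref{eq.Poho1}, $P'$ solves the Volterra equation
\begin{align*}
 P'(\theta)=\frac{v'(\theta)}{nv(\theta)}\left[mP(0)+\int_0^\theta\Big(m+N(n-1)\frac{\sin^nt}{\sin^n\theta}\Big)P'(t)\dd t\right].
\end{align*}
Its kernel is nonnegative, and bounded for $\theta$ in compact subsets of $[0,\pi)$. Solving by iteration, we obtain $P'=P(0)\psi$ on $[0,\pi)$, where $\psi\geq\frac{mv'}{nv}\geq0$. On the other hand, \eqref{eq.Poho1} gives $\int_0^\pi\sin^n\theta\,P'\dd\theta=0$. Since $v'\not\equiv0$, this forces $P(0)=0$, and then $P\equiv0$.
\end{proof}

\begin{proposition}\label{prop.fiber}
Let $M_2^n$ be closed and connected with $\Ric\geq n-1$. Let $u$ be a positive Lipschitz function on $M_2$, and define $U,j$ by \eqref{eq.Uj}. Then
\begin{align}\label{eq.fiber}
 \int_{M_2}\Big(\frac{p-2}{n-1}|\nabla u|^2+u^2\Big)\geq U^2k(j).
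\end{align}
\end{proposition}

\begin{proof}
\textbf{Step 1:} By Lemma \ref{lem.rearr} and homogeneity, we may assume that $M_2=\Sp^n$ and $\int|u|^p=1$. Put
\begin{align*}
 \ell(u):=\int|u|^q\in(0,1],\qquad C(u):=\int\big((p-2)|\nabla u|^2+(n-m)u^2\big),\qquad\gamma:=\frac{m(m-1)}{N-1}.
\end{align*}
By the Cauchy-Schwarz inequality,
\begin{align}\label{eq.CS}
 \ell^2\leq\int u^2,
\end{align}
and the inequality is strict if $u$ is positive and nonconstant. We claim that
\begin{align}\label{eq.Phi}
 \Phi(u):=\ell^{\frac{2m}n}\big(C+\gamma\ell^2\big)\geq\Phi(1)=\frac{n(n-1)}{N-1}.
\end{align}
Assuming this, \eqref{eq.CS} gives
\begin{align*}
 \int\Big(\frac{p-2}{n-1}|\nabla u|^2+u^2\Big)
 \geq\frac{C+(m-1)\ell^2}{n-1}
 \geq\frac{n\ell^{-\frac{2m}n}+(m-1)\ell^2}{N-1}.
\end{align*}
Since $\ell=U^q$ and $j=U^{-p}$, we have $\ell^2=U^2j^{-1}$ and $\ell^{-2m/n}=U^2j^\beta$. So \eqref{eq.fiber} follows from \eqref{eq.Phi}.

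\textbf{Step 2:} Fix $\ell_0\in(0,1)$, and minimize $\Phi$ among all $u\in H^1(\Sp^n)$ with $\int|u|^p=1$ and $\ell(u)\geq\ell_0$. Minimizing sequences are bounded in $H^1$, and the embedding $H^1(\Sp^n)\subset L^p$ is compact because $N>n$. Hence a minimizer $u$ exists. By Lemma \ref{lem.rearr}, we may take it to be a nonnegative nonincreasing function of $\theta$. As $\ell_0$ is arbitrary, \eqref{eq.Phi} will follow once we show that $u$ is constant.

Suppose it is not. Then $u^{p-1}$ and $u^{q-1}$ are linearly independent, so the multiplier rule applies, and the multiplier of the constraint $\ell\geq\ell_0$ is nonnegative. Thus $u$ is a critical point of $C+\delta\ell$ under the constraint $\int|u|^p=1$, for some number $\delta\leq2\gamma\ell+\frac{2m}{n\ell}(C+\gamma\ell^2)$. Equivalently,
\begin{align}\label{eq.delta}
 \frac n{2m}\delta\ell\leq C+\frac Nm\gamma\ell^2.
\end{align}

\textbf{Step 3:} The Euler-Lagrange equation is subcritical and $q>2$. Therefore $u$ is positive and smooth, by elliptic regularity and the strong maximum principle. Let $v:=u^{-\frac2{N-2}}$. Then
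\begin{align*}
 C=\int v^{-N}\big((N-2)|\nabla v|^2+(n-m)v^2\big),\qquad\ell=\int v^{1-N},\qquad\int v^{-N}=1,
\end{align*}
and the Euler-Lagrange equation is \eqref{eq.v} with $2mc=\frac{N-1}{N-2}\delta$. By Lemma \ref{lem.P},
\begin{align*}
 (N-1)\int v^{-N}|\nabla v|^2=\int v^{1-N}\Delta v=n\Big(c\ell-\int u^2\Big).
\end{align*}
Since $\frac{n(N-2)}{N-1}+m-n=\frac Nm\gamma$, it follows that
\begin{align*}
 C=\frac n{2m}\delta\ell-\frac Nm\gamma\int u^2.
\end{align*}
Together with \eqref{eq.delta}, this gives $\int u^2\leq\ell^2$, which contradicts the strict form of \eqref{eq.CS}.
\end{proof}

\begin{remark}
If $\gamma\ell^2$ is replaced by the larger quantity $\gamma\int u^2$, then $\Phi$ becomes a multiple of Case's weighted Yamabe quotient \cite{Cas15} with constant density.
\end{remark}

\section{The reduced problem on the first factor}\label{sec3}

For an interval $I\subset[0,\pi]$, let $\nu_I$ be the probability measure on $I$ proportional to $\sin^{m-1}\theta\dd\theta$, and set
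\begin{align*}
 \mathcal F_I(U,j):=\int_I\Big(\frac{(U')^2}{\lambda j}+U^2k(j)\Big)\dd\nu_I,\qquad
 \mathcal V_I(U,j):=\int_IU^pj\dd\nu_I.
\end{align*}
We drop the subscript when $I=[0,\pi]$. The goal of this section is the following.

\begin{proposition}\label{prop.base}
Let $U>0$ be Lipschitz on $[0,\pi]$, and let $j\geq1$ be bounded and measurable. Then
\begin{align}\label{eq.base}
 \mathcal F(U,j)\geq\mathcal V(U,j)^{2/p},
\end{align}
with equality only if $U$ is constant and $j=1$ a.e.
\end{proposition}

We first show that the Euler-Lagrange system has no monotone arc joining two critical points of $U$. Such an arc would consist of a part where $j>1$ followed by a part where $j=1$. The two parts force opposite signs on a Pohozaev function at the point where they meet.

\begin{lemma}\label{lem.ODE}
Let $0\leq a<b\leq\pi$ and $\mu\in\mathbb R$. There are no continuous functions $U>0$, $j\geq1$ and $\xi$ on $[a,b]$, with $U,\xi\in C^1(a,b)$, such that $\xi(a)=\xi(b)=0$, $\xi>0$ on $(a,b)$, and
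\begin{align}\label{eq.system}
 \begin{cases}
 U'=-j\xi,\\[2pt]
 \xi'+(m-1)\cot\theta\,\xi=F:=\lambda\big(\frac p2\mu U^{p-1}j-Uk(j)\big),\\[2pt]
 k'(j)=\max\{1,P\},\quad\text{where } P:=\dfrac{\xi^2}{\lambda U^2}+\mu U^{p-2}.
 \end{cases}
\end{align}
\end{lemma}

\begin{proof}
Suppose that such functions exist.

\textbf{Step 1:} We begin with the evolution of the P-function. The function $\sin^{m-1}\theta\,\xi$ is positive on $(a,b)$, vanishes at both ends, and has derivative $\sin^{m-1}\theta\,F$. Hence
\begin{align}\label{eq.Fsign}
 F(a)\geq0\geq F(b).
\end{align}
In particular $\mu>0$. After multiplying $U$ and $\xi$ by the same constant, we may assume $\mu=\frac2p$. Define
\begin{align}\label{eq.E}
 E:=U^2\max_{t\geq1}\big(tP-k(t)\big)=\frac{j\xi^2}{\lambda}+\frac2pU^pj-U^2k(j).
\end{align}
The maximum is attained at $t=j$, and it is a $C^1$ function of $P$ with derivative $j$. So $E$ is $C^1$ on $(a,b)$, and may be differentiated with $j$ held fixed:
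\begin{align}\label{eq.E'}
 E'=\frac{2j\xi}\lambda(\xi'-F)=-\frac{2(m-1)}\lambda\cot\theta\,j\xi^2.
\end{align}
Moreover, $E$ has the sign of $P-1$, and $j=1$ wherever $E\leq0$. Writing $E^+=\max\{E,0\}$, we get from \eqref{eq.k} that
\begin{align}\label{eq.E+}
 \frac{E^+}{U^2}=jk'(j)-k(j)=\frac{2(m-1)}{N-1}(j^\beta-j^{-1}),\qquad
 U^2k(j)=\frac{U^2}j+\frac{nE^+}{2(m-1)}.
\end{align}

At $b$ we have $\xi=0$ and, by \eqref{eq.Fsign}, $U^pj\leq U^2k(j)$. Thus $E(b)<0$. Let $\theta_0\in[a,b)$ be the smallest number such that $E<0$ on $(\theta_0,b]$. On $[\theta_0,b]$ we then have
\begin{align*}
 j=1,\qquad F=f(U),\quad\text{where } f(t):=\lambda(t^{p-1}-t).
\end{align*}

\textbf{Step 2:} We show that $a<\theta_0\leq\frac\pi2$, and that $A:=\xi/\sin\theta$ is decreasing on $[\theta_0,b)$.

On $(\theta_0,b)$, put $B:=-\sin\theta\,A'=m\cot\theta\,\xi-f(U)$. By \eqref{eq.system},
\begin{align*}
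 (\sin^m\theta\,B)'&=\sin^m\theta\,\xi\,\big(f'(U)-m\big),\\
 (\sin^m\theta\,\xi^2)'&=\sin^m\theta\,\xi\,\big(2f(U)-(m-2)\cot\theta\,\xi\big).
\end{align*}
Since $m=(p-2)\lambda$, we have $f'(U)-m=\lambda(p-1)(U^{p-2}-1)$. Let $\kappa:=\frac{4n}{N+2}$, so that $(p-1)\kappa=m+2-(p-1)(m-2)=\frac{mn}\lambda$. Consider
\begin{align*}
 Q:=\sin^m\theta\,\Big[\big((m-2)U+\kappa\big)B-m\xi^2\Big],
\end{align*}
which extends continuously to $[\theta_0,b]$. The formulas above yield
\begin{align}\label{eq.Q'}
 Q'&=\sin^m\theta\,\xi\,\Big[\big((m-2)U+\kappa\big)\big(f'(U)-m\big)-(m+2)f(U)\Big]\notag\\
 &=-mn\sin^m\theta\,\xi\,(U^{p-2}-1)(U-1).
\end{align}
As $U$ is strictly decreasing, so is $Q$. By \eqref{eq.Fsign} we have $Q(b)\geq0$, and hence $Q>0$ on $[\theta_0,b)$. It follows that $B>0$, so $A$ is decreasing.

If $\theta_0=a$, then \eqref{eq.Fsign} would give $Q(a)\leq0$. Therefore $\theta_0>a$, $E(\theta_0)=0$ and $E'(\theta_0)\leq0$. Now \eqref{eq.E'} shows that $\theta_0\leq\frac\pi2$, and that $E>0$ on $[a,\theta_0)$.

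\textbf{Step 3:} We derive a Pohozaev identity valid on both sides of $\theta_0$. Let
\begin{align*}
 c_0:=\frac{m(N-1)}{2(m-1)}=\frac N2+\frac n{2(m-1)},\qquad\text{so that}\quad\frac{2(m-1)c_0}\lambda=p+2,
\end{align*}
and define the continuous function
\begin{align*}
 Z:=\sin^m\theta\,\Big(c_0E+\frac{U^2}j\Big)-2\sin^{m-1}\theta\cos\theta\,U\xi.
\end{align*}
By \eqref{eq.E+}, $j$ is $C^1$ on $(a,b)\setminus\{\theta_0\}$. On this set, \eqref{eq.system} and \eqref{eq.E'} give
\begin{align*}
 Z'=\sin^{m-1}\theta\cos\theta\,\Big(mc_0E+\frac{mU^2}j-pj\xi^2-2UF\Big)-\sin^m\theta\,\frac{U^2j'}{j^2}.
\end{align*}
From \eqref{eq.E} we obtain $2UF+pj\xi^2=\frac{mN}2E+mU^2k(j)$. Using the second identity in \eqref{eq.E+}, we arrive at
\begin{align}\label{eq.Z'}
 Z'=\frac{mn}{2(m-1)}\sin^{m-1}\theta\cos\theta\,\min\{E,0\}-\sin^m\theta\,\frac{U^2j'}{j^2}.
\end{align}

\textbf{Step 4:} We use the interval $(a,\theta_0)$ to show that $Z(\theta_0)\geq0$.

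At a point of this interval where $Z\leq0$, we have $2\cot\theta\,U\xi>c_0E>0$. Hence, at such a point,
\begin{align*}
 \Big(\frac E{U^2}\Big)'=\frac{2j\xi}{U^3}\Big(E-\frac{m-1}\lambda\cot\theta\,U\xi\Big)
 <\frac{2j\xi}{U^3}\Big(1-\frac{p+2}4\Big)E<0.
\end{align*}
By \eqref{eq.E+} this means $j'<0$, and then $Z'>0$ by \eqref{eq.Z'}. Thus $Z'>0$ wherever $Z\leq0$ in $(a,\theta_0)$. Since $Z(a)\geq0$, we conclude that $Z(\theta_0)\geq0$.

\textbf{Step 5:} We use the interval $(\theta_0,b)$ to show that $Z(\theta_0)<0$.

Let $\widetilde Z:=Z-\frac n{2(m-1)}\sin^m\theta\,E$. Then $\widetilde Z(\theta_0)=Z(\theta_0)$, and by \eqref{eq.E'}, \eqref{eq.Z'} and \eqref{eq.Fsign},
\begin{align*}
 \widetilde Z'=\frac n\lambda\sin^m\theta\cot\theta\,\xi^2\ \text{ on }(\theta_0,b),\qquad
 \widetilde Z(b)=\frac{N-2}2\sin^mb\,\big(U(b)^p-U(b)^2\big)\leq0.
\end{align*}
So it is enough to prove that
\begin{align}\label{eq.goal}
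 \int_{\theta_0}^b\sin^m\theta\cot\theta\,\xi^2\dd\theta>0.
\end{align}
Extend $A$ by zero to $[b,\pi]$. By Step 2, $A^2$ is nonincreasing on $[\theta_0,\pi]$. The function
\begin{align*}
 \omega(\theta):=(\sin^m\theta-\sin^m\theta_0)\sin\theta\cos\theta
\end{align*}
satisfies $\omega(\pi-\theta)=-\omega(\theta)$, and it is nonnegative on $[\theta_0,\frac\pi2]$ and on $[\pi-\theta_0,\pi]$. Therefore
\begin{align*}
 \int_{\theta_0}^\pi\omega A^2\dd\theta=\int_{\theta_0}^{\pi/2}\omega(\theta)\big(A(\theta)^2-A(\pi-\theta)^2\big)\dd\theta+\int_{\pi-\theta_0}^\pi\omega A^2\dd\theta\geq0.
\end{align*}
Combining this with \eqref{eq.E'} and $E(\theta_0)=0$, we get
\begin{align*}
 \int_{\theta_0}^b\sin^m\theta\cot\theta\,\xi^2\dd\theta\geq\sin^m\theta_0\int_{\theta_0}^b\cot\theta\,\xi^2\dd\theta=-\frac{\lambda\sin^m\theta_0}{2(m-1)}E(b)>0.
\end{align*}
This proves \eqref{eq.goal}. Steps 4 and 5 contradict each other, and the lemma follows.
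\end{proof}

\begin{remark}
The sharp value $\lambda=\frac m{p-2}$ is what makes \eqref{eq.Q'} factor. For $m\geq3$, this identity is the local form of the Kazdan-Warner identity \cite{KW75} on $\Sp^m$, applied to the shifted function $U+\frac\kappa{m-2}$.
\end{remark}

Since Lemma \ref{lem.ODE} allows arbitrary endpoints, we can obtain compactness by removing the poles and imposing a positive lower bound on $U$.

\begin{proof}[Proof of Proposition \ref{prop.base}]
\textbf{Step 1:} Suppose that $U$ is constant on an interval $I$. Convexity gives $k(j)\geq j$. Hence, with $\bar j:=\int_Ij\dd\nu_I\geq1$,
\begin{align}\label{eq.const}
 \mathcal F_I(U,j)\geq U^2\bar j\geq U^2\bar j^{\,2/p}=\mathcal V_I(U,j)^{2/p}.
\end{align}
Equality throughout requires $j=1$ a.e.

\textbf{Step 2:} Suppose that \eqref{eq.base} fails for some pair $(U_0,j_0)$. Then it also fails on $I=[\varepsilon,\pi-\varepsilon]$ for some $\varepsilon>0$. Scale $U_0$ so that $\mathcal V_I(U_0,j_0)=1>\mathcal F_I(U_0,j_0)$, and fix $0<\eta<\min U_0$. We minimize $\mathcal F_I$ over absolutely continuous $U\geq\eta$ and measurable $j\geq1$ with $\mathcal V_I(U,j)=1$.

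The density of $\nu_I$ lies between two positive constants. Along a minimizing sequence, $j$ is bounded in $L^\beta$, $U$ in $L^p$, and $U'/\sqrt j$ in $L^2$. By H\"older's inequality, $U'$ is bounded in $L^s$ with $s=\frac{2\beta}{\beta+1}>1$. After passing to a subsequence, $U$ converges uniformly and $(U',j)$ converges weakly in $L^s\times L^\beta$. The constraints pass to the limit. The functional is lower semicontinuous, because $k$ and $(z,j)\mapsto z^2/j$ are convex. So a minimizer $(U,j)$ exists. Since $\mathcal F_I(U,j)<1$, \eqref{eq.const} shows that $U$ is not constant.

\textbf{Step 3:} Let $K:=\{U=\eta\}$ and $\xi:=-U'/j$. A nonzero nonnegative variation of $U$ supported in $I\setminus K$ can be used with either sign and changes $\mathcal V_I$ to first order. Using it to restore the constraint, we obtain $\mu\in\mathbb R$ such that $\mathcal F_I-\mu\mathcal V_I$ has nonnegative first variation in all directions compatible with $U\geq\eta$ and $j\geq1$.

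Bounded variations of $j$ give $k'(j)\geq P$ a.e., with equality where $j>1$. This is the third equation in \eqref{eq.system}. Variations of $U$ give
\begin{align*}
 -\int_I(\xi\varphi'+F\varphi)\sin^{m-1}\theta\dd\theta\geq0
\end{align*}
for all nonnegative $\varphi\in C^1(\mathbb R)$, with equality for all $\varphi\in C^1(\mathbb R)$ that vanish near $K$. Here $F\in L^1(I)$. In other words, if $G:=\mathbf 1_I\sin^{m-1}\theta\,\xi$, then $G'-\mathbf 1_I\sin^{m-1}\theta\,F$ is a nonnegative measure on $\mathbb R$ supported in $K$.

Thus $G$ has bounded variation, and it can only jump upward, at points of $K$. At a point $\theta\in K$ the function $U$ attains its minimum, which forces $G(\theta-)\geq0\geq G(\theta+)$. Hence $G$ is continuous on $\mathbb R$ and vanishes on $K\cup\partial I$.

It follows that $\xi$ and $j$ have continuous representatives, and that \eqref{eq.system} holds classically where $\xi\neq0$. As $U$ is not constant, $\xi\not\equiv0$. Replacing $\theta$ by $\pi-\theta$ if necessary, we may assume that $\{\xi>0\}$ is nonempty. Any component of this set contradicts Lemma \ref{lem.ODE}. This proves \eqref{eq.base}.

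\textbf{Step 4:} Suppose that $(U,j)$ attains equality in \eqref{eq.base}. Then it minimizes $\mathcal F-\mathcal V^{2/p}$ among the pairs allowed in the proposition. The same variations, now on $[0,\pi]$ and without an obstacle, give \eqref{eq.system} in the weak sense. Both $\xi$ and $F$ are bounded, so
\begin{align*}
 \sin^{m-1}\theta\,\xi(\theta)=\int_0^\theta F\sin^{m-1}t\dd t=-\int_\theta^\pi F\sin^{m-1}t\dd t.
\end{align*}
Thus $\xi$, and with it $j$, is continuous on $[0,\pi]$, and $\xi(0)=\xi(\pi)=0$. As above, Lemma \ref{lem.ODE} gives $\xi\equiv0$. So $U$ is constant, and $j=1$ by Step 1.
\end{proof}

\section{Proof of Theorems \ref{thm.spheres}, \ref{thm.parallel} and \ref{thm.Sobolev}}\label{sec4}

\begin{proof}[Proof of Theorem \ref{thm.Sobolev}]
\textbf{Step 1:} By density, it suffices to prove \eqref{eq.Sobolev} for smooth positive $u$. The equality case also reduces to such functions. Indeed, once \eqref{eq.Sobolev} is known, the absolute value of a nonzero extremal $u$ is a weak solution of a Yamabe-type equation. It is smooth and positive by Trudinger's regularity theorem and the maximum principle (see \cite{LP87}), and hence $u=\pm|u|$.

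For $x\in M_2$, let $u^*(\cdot,x)$ be the rearrangement of $u(\cdot,x)$ given by Lemma \ref{lem.rearr}. By the case $s=\infty$ of that lemma, $u^*$ is a positive Lipschitz function on $[0,\pi]\times M_2$. It has the same $L^2$ and $L^p$ norms as $u$. The case $s=2$ gives
\begin{align}\label{eq.Steiner}
 \int|\partial_\theta u^*|^2\leq\int|\nabla_1u|^2,\qquad\int|\nabla_2u^*|^2\leq\int|\nabla_2u|^2,
\end{align}
where $[0,\pi]$ carries the measure $\nu$. For the second inequality, apply the contraction property to difference quotients in $x$ along each vector of an orthonormal frame.

\textbf{Step 2:} Define $U(\theta)$ and $j(\theta)$ by \eqref{eq.Uj} for the function $u^*(\theta,\cdot)$. Since $q-1=\frac p2$, the Cauchy-Schwarz inequality yields, for a.e.\ $\theta$,
\begin{align*}
 U^p(U')^2=\Big(\int_{M_2}(u^*)^{p/2}\partial_\theta u^*\Big)^2\leq U^pj\int_{M_2}|\partial_\theta u^*|^2.
\end{align*}
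Combining this with \eqref{eq.Steiner} and Propositions \ref{prop.fiber} and \ref{prop.base}, we obtain
\begin{align*}
 \int\Big(\frac{p-2}m|\nabla_1u|^2+\frac{p-2}{n-1}|\nabla_2u|^2+u^2\Big)\geq\mathcal F(U,j)\geq\mathcal V(U,j)^{2/p}=\|u\|_p^2.
\end{align*}
This is \eqref{eq.Sobolev}. If equality holds, then $U$ is constant and $j\equiv1$. So $u^*$ is constant, and therefore $u$ is constant as well.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.parallel}]
By Myers' theorem, the universal cover of $M$ is compact. Normalized integrals do not change under lifting, so we may assume that $M$ is simply connected. By de Rham's theorem, $M$ is then a product of at least two Einstein manifolds $M_i^{m_i}$ with $\Ric=\rho_ig_i$, where $\rho_i>0$ and $m_i\geq2$. Put
\begin{align*}
 D_i:=\frac1{\rho_i}\int_M|\nabla_iu|^2,
\end{align*}
which is invariant under rescaling of the factors.

Fix $i$, and let $m=m_i$ and $n=N-m_i$. Rescale $M_i$ to have Einstein constant $m-1$, and each of the other factors to have Einstein constant $n-1$. Theorem \ref{thm.Sobolev}, applied to $M_i$ and the product of the other factors, gives
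\begin{align}\label{eq.vertex}
 \frac{\|u\|_p^2-\|u\|_2^2}{p-2}\leq\sum_lD_l-\frac{D_i}{m_i},
\end{align}
with strict inequality unless $u$ is constant. Now let
\begin{align*}
 t_i:=m_i\Big(1-\frac{(N-1)\rho_i}R\Big).
\end{align*}
The upper Ricci bound says that $t_i\geq0$, and $\sum_it_i=1$ because $R=\sum_im_i\rho_i$. Averaging \eqref{eq.vertex} with these weights, we get
\begin{align*}
 \frac{\|u\|_p^2-\|u\|_2^2}{p-2}\leq\sum_i\Big(1-\frac{t_i}{m_i}\Big)D_i=\frac{N-1}R\int_M|\nabla u|^2,
\end{align*}
again with strict inequality unless $u$ is constant. Since $p-2=\frac4{N-2}$, this is \eqref{eq.Yamabe}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.spheres}]
Here $\rho_1=\frac{m-1}{r_1^2}$, $\rho_2=\frac{n-1}{r_2^2}$, $R=m\rho_1+n\rho_2$ and $\lambda_1=\min\{\frac m{r_1^2},\frac n{r_2^2}\}$. A direct computation shows that
\begin{align*}
 \frac m{r_1^2}\geq\frac R{N-1}\iff\frac{r_1^2}{r_2^2}\leq\frac m{n-1}\iff\rho_2\leq\frac R{N-1},
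\end{align*}
and likewise with the factors exchanged. Hence \eqref{eq.stable}, \eqref{eq.range} and $\Ric\leq\frac R{N-1}g$ are all equivalent. In particular, \eqref{eq.range} is necessary.

Conversely, assume \eqref{eq.range}. The proof of Theorem \ref{thm.parallel} used the non-Einstein hypothesis only to produce two factors, so it applies for every ratio in this range. It gives \eqref{eq.Yamabe}, with equality only for constant functions.
\end{proof}

\end{document}
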